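\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\oca}{\mathcal{O}}
\newcommand{\hca}{\mathcal{H}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Examples of Anosov actions of $\RR\times\ZZ^{\ell}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all $\ell\geq 1$ and $n\geq 2\ell+3$, some closed $n$-manifold carries a
volume preserving Anosov action of $\RR\times\ZZ^\ell$ in which every nonzero element is
weakly mixing, and which is not topologically conjugate to any totally Anosov action. Both
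properties persist on finite covers. Such an action has no rank one factors, not even
measurable ones, and is not algebraic. Hence the Katok--Spatzier conjecture is false for
actions with one-dimensional orbits, a case left open by Spatzier and Vinhage.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A single Anosov diffeomorphism or flow can be perturbed in many ways, whereas hyperbolic
actions of higher rank abelian groups tend to be rigid (see $\S$\ref{prel} for the
terminology). A. Katok and R. Spatzier proved local rigidity for the standard algebraic
examples \cite{KS}. The conjecture bearing their names asserts that {\it a transitive
$C^\infty$ Anosov action of $\RR^k\times\ZZ^\ell$, $k+\ell\geq 2$, on a closed manifold,
without rank one factors, is $C^\infty$ conjugate to an algebraic action up to a finite cover}
(see \cite{SV,V}). The irreducibility hypothesis has the following meaning.

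\begin{definition}\label{factor}
Let $\alpha$ be an action of $\RR^k\times\ZZ^\ell$ on a closed connected manifold $M$. A
{\it finite lift} of $\alpha$ is an action of a finite index subgroup on a connected finite
cover of $M$ which projects to $\alpha$. A {\it rank one factor} of $\alpha$ is a smooth
submersion onto a manifold of positive dimension which intertwines a finite lift of $\alpha$
with a fixed point free flow or with a diffeomorphism, through a continuous homomorphism
onto $\RR$ or $\ZZ$, respectively.
\end{definition}

F. Rodriguez Hertz and Z. Wang \cite{RHW} established global rigidity for Anosov
$\ZZ^\ell$-actions on tori and nilmanifolds whose linearization has no rank one factors. On
arbitrary manifolds, R. Spatzier and K. Vinhage \cite{SV} proved the conjecture for cone
transitive totally Cartan actions. In the opposite direction, Vinhage \cite{V} found
counterexamples for $\RR^2$ by taking time changes of a product of two Anosov flows (these
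time changes are studied further in \cite{MS}).

That construction needs two continuous directions, since the speed of each one is made to
depend on the position in the other factor. In the discussion following the statement of the
conjecture in \cite{SV}, it is pointed out that the counterexample is available only for
$k\geq 2$, and that the conjecture may still hold for $k\leq 1$. For $k=1$, that is, for a flow
and $\ell$ diffeomorphisms which all commute, one is led to ask:

\begin{itemize}
\item[(i)] Does the conjecture hold for $\RR\times\ZZ^\ell$, at least for volume preserving,
cone transitive Cartan actions?

\item[(ii)] Does it hold if continuous and measurable rank one factors are also forbidden?
(This stronger hypothesis is discussed in \cite{V}.)

\item[(iii)] Is a transitive Anosov action of $\RR\times\ZZ^\ell$ without rank one factors at
least topologically conjugate to a totally Anosov one?

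\item[(iv)] D. Damjanovi\'c and J. Zhang \cite{DZ} proved that rank one factors persist under
small perturbations for a large class of Anosov $\ZZ^\ell$-actions. Do they always persist for
Anosov actions of $\RR\times\ZZ^\ell$?

\item[(v)] Are Anosov actions of $\RR\times\ZZ^\ell$ without rank one factors locally rigid?
\end{itemize}

In this paper we answer all five questions negatively, for every $\ell\geq 1$. We construct, in
each dimension $n\geq 2\ell+3$, a volume preserving non-algebraic Anosov action of
$\RR\times\ZZ^\ell$ all of whose nonzero elements are weakly mixing (Theorem \ref{main}). The
smallest example is a Cartan action of $\RR\times\ZZ$ on a $5$-manifold.

The device of coupling Anosov flows through a cocycle is due to Vinhage \cite{V}. We apply
it to a geodesic flow and $\ell$ suspensions of hyperbolic toral automorphisms, and we choose
$\ell$ components of the cocycle to be given by closed $1$-forms with integer periods. These
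forms define a map to $\TT^\ell$, and $\RR\times\ZZ^\ell$ acts on its fibers. Because the forms
are cohomologically nontrivial on the geodesic factor, the toral automorphisms are not factors
of this action. The remaining component of the cocycle removes the geodesic flow as a factor.
Ergodicity of all the nonzero elements is then obtained from a version of the classical
arguments of Hopf and Mautner, in which the central limit theorem supplies the contraction
for those elements that have no drift along the geodesic flow.

\section{Anosov actions with one-dimensional orbits}\label{prel}

Let $\alpha$ be a smooth locally free action of $\RR^k\times\ZZ^\ell$ on a closed manifold $M$,
and let $\oca$ be the foliation by $\RR^k$-orbits. An element $a$ is {\it Anosov} if there is a
continuous $\alpha(a)$-invariant splitting $TM=E^s_a\oplus T\oca\oplus E^u_a$, with
$E^s_a,E^u_a\neq 0$, such that the iterates of $\alpha(a)$ contract $E^s_a$ and those of
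$\alpha(-a)$ contract $E^u_a$ at a uniform exponential rate. The splitting is then invariant
under the whole action. Following \cite{SV}, the action is called {\it Anosov} if it has an
Anosov element, {\it totally Anosov} if the directions of its Anosov elements are dense in the
projective space of $\RR^{k+\ell}$, and {\it Cartan} if it is Anosov and the minimal nonzero
intersections of bundles $E^s_a$ are one-dimensional. It is {\it cone transitive} if some point
has a dense orbit under the elements in an open cone of $\RR^{k+\ell}$, and all nonzero
elements of the group in the closure of this cone are Anosov. An {\it algebraic} action is an
action by translations and automorphisms on a compact quotient $K\backslash H/\Lambda$ of a
Lie group $H$, where $K$ is compact and $\Lambda$ is a lattice.

From now on $k=1$, and $V_0$ denotes the vector field generating the $\RR$-action. We recall
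four standard facts.

\begin{itemize}
\item[(A)] An element $a$ is Anosov as soon as the map induced by $\dif\alpha(a)$ on
$TM/\RR V_0$ is uniformly hyperbolic, with nonzero stable and unstable bundles. Indeed,
$\dif\alpha(a)V_0=V_0$, so these bundles have invariant lifts to $TM$, given by geometrically
convergent series.

\item[(B)] If $a$ is Anosov, then so is every element whose direction is close enough to that of
$a$. Thus for a totally Anosov action the directions of the non-Anosov elements form a nowhere
dense set.

\item[(C)] The fixed point set of an Anosov element is locally contained in an arc of an
$\RR$-orbit, since the map induced on a small transversal has a hyperbolic fixed point.

\item[(D)] An algebraic Anosov action is totally Anosov. Its derivative is given by constant
commuting linear maps, and the logarithms of the moduli of their joint eigenvalues are
linear functionals of $a$. Every element outside the kernels of the nonzero functionals is
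Anosov.
\end{itemize}

We shall also use three classical results. Let $A$ be a hyperbolic automorphism of $\TT^d$ and
let $v:\TT^d\to\RR$ be smooth with zero mean. Put $S_nv=\sum_{j=0}^{n-1}v\circ A^j$ and
$S_{-n}v=-(S_nv)\circ A^{-n}$ for $n\geq 0$.

\begin{itemize}
\item[(E)] (Central limit theorem; see \cite[Chapter 4]{PP}.) If the sum of $v$ over some periodic
orbit is nonzero, then $S_nv/\sqrt n$ converges in distribution, with respect to Lebesgue measure,
to a centered normal law of positive variance.

\item[(F)] (Eagleson \cite{E}; see also \cite{Z}.) If the Birkhoff sums of a function under an
ergodic probability preserving map, divided by $\sqrt n$, converge in distribution, then they
have the same limit law with respect to every absolutely continuous probability measure.

\item[(G)] (Sigmund \cite{S}.) The measures equidistributed on single periodic orbits of $A$ are
weak-$*$ dense among all $A$-invariant probability measures. In particular, the closure of the
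set of averages of $v$ over periodic orbits is an interval containing $0$.
\end{itemize}

\section{Construction of examples}\label{constr}

\begin{theorem}\label{main}
Let $\ell\geq 1$ and $d_1,\dots,d_\ell\geq 2$. There is a $C^\infty$ action $\alpha$ of
$\RR\times\ZZ^\ell$ on a closed connected manifold $M$ of dimension $3+d_1+\dots+d_\ell$ with
the following properties.
\begin{itemize}
\item[(a)] $\alpha$ is Anosov and preserves a smooth volume. It is Cartan if all $d_i=2$.
\item[(b)] In every finite lift of $\alpha$, each nonzero element is weakly mixing with respect
to the volume.
\item[(c)] No finite lift of $\alpha$ is topologically conjugate to a totally Anosov action.
\end{itemize}
\end{theorem}

\begin{proof}
We first fix the data. Let $Y=\Gamma\backslash\mathrm{PSL}(2,\RR)$ be the unit tangent bundle of
a closed orientable hyperbolic surface. The universal cover $G$ of $\mathrm{PSL}(2,\RR)$ acts on
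$Y$ on the right, and we regard elements of $\mathfrak{sl}(2,\RR)$ as vector fields on $Y$. Take
a basis $X_0,H^+,H^-$ with $[X_0,H^\pm]=\pm H^\pm$ and $[H^+,H^-]=2X_0$, and put
$g_s=\exp(sX_0)$, $u^\pm_\eta=\exp(\eta H^\pm)$. Then $y\mapsto yg_s$ is the geodesic flow and
\begin{equation}\label{horo}
u^\pm_\eta\,g_s=g_s\,u^\pm_{e^{\mp s}\eta}.
\end{equation}
Choose a smooth map $f:Y\to\RR/\ZZ$ which is surjective on fundamental groups. Let
$\omega=\dif f$ and $\vp=\omega(X_0)$, and fix $C>0$ with $|\vp|\leq C$. For $g\in G$, let
$\Delta(y,g)$ be the integral of $\omega$ along the image, under $g'\mapsto yg'$, of a path from
the identity to $g$. Thus
\begin{equation}\label{delta}
\Delta(y,gg')=\Delta(y,g)+\Delta(yg,g'),\qquad
\Delta(y,g_s)=\int_0^s\vp(yg_\tau)\,\dif\tau.
\end{equation}

For $1\leq i\leq\ell$, choose a hyperbolic matrix $A_i\in\mathrm{SL}(d_i,\ZZ)$ and let
$$
Z_i=(\TT^{d_i}\times\RR)/\big((w,\tau+1)\sim(A_iw,\tau)\big).
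$$
We write $h_t[w,\tau]=[w,\tau+t]$ for the suspension flow, $X_i$ for its generator, and
$p_i:Z_i\to\RR/\ZZ$ for the map $[w,\tau]\mapsto\tau$. Choose smooth functions
$\rho_i:Z_i\to\RR$, each with zero mean and with nonzero integral over some closed orbit, so
small that
\begin{equation}\label{small}
\kappa:=C\sum_{i=1}^\ell\|\rho_i\|_\infty<\frac14.
\end{equation}
For instance, $\rho_i[w,\tau]=\ve\chi(\tau)\cos(2\pi w_1)$, $0\leq\tau\leq 1$, will do, where
$\chi\geq 0$ is a nonzero bump function supported in $(0,1)$, $w_1$ is the first coordinate of
$w$, and $\ve>0$ is small.

Points of $P=Y\times Z_1\times\dots\times Z_\ell$ are written $x=(y,z)$. We put
$\one=(1,\dots,1)\in\RR^\ell$, and on $P$ we put
$$
\rho=\rho_1+\dots+\rho_\ell,\qquad X=X_1+\dots+X_\ell,\qquad D=1+\vp\rho\in[1-\kappa,1+\kappa].
$$
Let $\Pi(s,t)(y,z)=(yg_s,h_{t_1}z_1,\dots,h_{t_\ell}z_\ell)$ be the product action of
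$\RR\times\RR^\ell$.

\medskip\noindent
{\it Step 1: the action.} Define
$$
\Theta(t,z)=\sum_{i=1}^\ell\int_0^{t_i}\rho_i(h_\tau z_i)\,\dif\tau,\qquad
\beta((s,t),x)=\big(s+\Theta(t,z),\;t-\Delta(y,g_s)\one\big).
$$
This is a cocycle: $\beta(c+c',x)=\beta(c,x)+\beta(c',\Pi(c)x)$. Given
$b=(r,m)\in\RR\times\RR^\ell$, the equation $\beta((s,t),x)=b$ is equivalent to
$$
t=m+\Delta(y,g_s)\one,\qquad s+\Theta\big(m+\Delta(y,g_s)\one,z\big)=r.
$$
The left side of the last equation equals $\Theta(m,z)$ at $s=0$, and its derivative in $s$ is a
value of $D$. Hence there is a unique solution $s=s(b,x)$, $t=t(b,x)$, it is smooth in $(b,x)$,
and
\begin{equation}\label{times}
s=\frac{r-\Theta(m,z)}{\theta}\quad\mbox{for some }\theta\in[1-\kappa,1+\kappa],
\qquad |t_i-m_i|\leq C|s|.
\end{equation}
Set $\alpha(b)x=\Pi(s(b,x),t(b,x))x$, that is,
\begin{equation}\label{change}
\alpha(\beta(c,x))x=\Pi(c)x.
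\end{equation}
By the cocycle identity, $\alpha$ is a smooth action of $\RR\times\RR^\ell$ on $P$ with the same
orbits as $\Pi$ (compare with \cite[Section 2]{V}). Let $V_0,\dots,V_\ell$ be its generators and
$V=V_1+\dots+V_\ell$. Differentiating (\ref{change}) gives $X_0=V_0-\vp V$ and
$X_i=\rho_iV_0+V_i$ for $i\geq 1$. Therefore
\begin{equation}\label{fields}
V_0=\frac{X_0+\vp X}{D},\qquad V=X-\rho V_0,\qquad
X_0\wedge\dots\wedge X_\ell=D\,V_0\wedge\dots\wedge V_\ell.
\end{equation}

Now consider the submersion
$$
q:P\to\TT^\ell,\qquad q(y,z)=\big(p_1(z_1)-f(y),\dots,p_\ell(z_\ell)-f(y)\big).
$$
We have $q(\Pi(s,t)x)=q(x)+t-\Delta(y,g_s)\one$, and so
\begin{equation}\label{level}
q(\alpha(r,m)x)=q(x)+m.
\end{equation}
Thus $\RR\times\ZZ^\ell$ preserves
$$
M=q^{-1}(0),
$$
and this restricted action, still denoted by $\alpha$, is the one in the theorem. It is locally
free since $V_0$ has no zeros. The manifold $M$ is a bundle over $Y$ with fiber
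$\TT^{d_1}\times\dots\times\TT^{d_\ell}$, so it is closed, connected and of the stated dimension.

\medskip\noindent
{\it Step 2: proof of} (a). Let $\mu_0$ be the product volume form of $P$ and let $\nu$ be its
contraction with $X_0\wedge\dots\wedge X_\ell$. The $X_i$ commute and preserve $\mu_0$, so $\nu$
is closed. Its contraction with any vector tangent to the orbits of $\Pi$ vanishes, and hence
every $V_i$ preserves $\nu$ by Cartan's formula. By (\ref{fields}), $D\mu_0$ is the unique top
degree form whose contraction with $V_0\wedge\dots\wedge V_\ell$ is $\nu$, so it is invariant too.
By (\ref{level}), $\dif q(V_0)=0$ and $\dif q(V_1),\dots,\dif q(V_\ell)$ is the standard basis
of $\RR^\ell$. The contraction of $D\mu_0$ with $V_1\wedge\dots\wedge V_\ell$ therefore restricts
to an invariant volume form on $M$.

The same description of $\dif q$ identifies $TM/\RR V_0$ with the restriction to $M$ of the normal
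bundle to the orbits of $\Pi$, namely
\begin{equation}\label{normal}
\bigoplus_{i=0}^\ell(E_i^s\oplus E_i^u),
\end{equation}
where $E^s_i,E^u_i$ are the strong stable and unstable bundles of the Anosov flow of $X_i$. On this
bundle, $\dif\alpha(b)_x$ induces the same map as $\dif\Pi(s,t)_x$, with $s=s(b,x)$ and
$t=t(b,x)$ held fixed. Choose signs $\sigma_0,\dots,\sigma_\ell\in\{\pm1\}$ and let
$$
a=(r,m)=\big(\sigma_0/(2C),\sigma_1,\dots,\sigma_\ell\big)\in\RR\times\ZZ^\ell.
$$
For $n\geq 1$ we have $|\Theta(nm,z)|\leq n\kappa/C$, so (\ref{times}) yields, for every $x$,
$$
\frac{n(\frac12-\kappa)}{C(1+\kappa)}\leq\sigma_0\,s(na,x)\leq\frac{n(\frac12+\kappa)}{C(1-\kappa)},
\qquad \sigma_i\,t_i(na,x)\geq n\,\frac{\frac12-2\kappa}{1-\kappa}.
$$
Both lower bounds are positive multiples of $n$, by (\ref{small}). It follows from (A) that $a$ is
Anosov. It contracts $E_i^s$ and expands $E_i^u$ if $\sigma_i=1$, and does the opposite if
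$\sigma_i=-1$. Given any two summands of (\ref{normal}), some choice of signs contracts the
first and expands the second. If all $d_i=2$, the summands are lines, so $\alpha$ is Cartan.

\medskip\noindent
{\it Step 3: horocycles for $\alpha$.} For $x=(y,z)\in M$ define
$$
U^\pm_\eta(x)=\alpha\big(0,\Delta(y,u^\pm_\eta)\one\big)(yu^\pm_\eta,z),
$$
using the action on $P$. Since $q(yu^\pm_\eta,z)=-\Delta(y,u^\pm_\eta)\one$, this point lies in
$M$ by (\ref{level}). It depends smoothly on $(\eta,x)$, and $U_0^\pm$ is the identity. We claim
that
\begin{equation}\label{commute}
\alpha(b)\,U^\pm_\eta(x)=U^\pm_{e^{\mp s}\eta}(\alpha(b)x),\qquad s=s(b,x),
\end{equation}
for all $b\in\RR\times\ZZ^\ell$. Write $c=(s,t(b,x))$, $u=u^\pm_\eta$,
$u'=u^\pm_{e^{\mp s}\eta}$, $\delta=\Delta(y,u)$, $\delta'=\Delta(yg_s,u')$, and
$\alpha(b)x=\Pi(c)x=(yg_s,z')$. By (\ref{horo}) and (\ref{delta}),
$\delta+\Delta(yu,g_s)=\Delta(y,g_s)+\delta'$. Hence
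$\beta(c,(yu,z))=b+(0,(\delta-\delta')\one)$, and (\ref{change}) gives
$$
\alpha\big(b+(0,(\delta-\delta')\one)\big)(yu,z)=(yug_s,z')=(yg_su',z').
$$
Applying $\alpha(0,\delta'\one)$ to both sides proves (\ref{commute}).

The group $G$ acts on $M$ by
\begin{equation}\label{flat}
(y,z)g=\big(yg,\,h_{\Delta(y,g)}z_1,\dots,h_{\Delta(y,g)}z_\ell\big),
\end{equation}
with generators $\bar\xi=\xi+\omega(\xi)X$, $\xi\in\mathfrak{sl}(2,\RR)$. They span an involutive
distribution $\hca$ of rank three. Let $W^\pm$ be the derivative of $U^\pm_\eta$ at $\eta=0$. By
(\ref{fields}),
$$
V_0=\bar X_0/D,\qquad W^\pm=H^\pm+\omega(H^\pm)V=\bar H^\pm-\rho\,\omega(H^\pm)V_0,
$$
so $W^+$ and $W^-$ are pointwise independent sections of $\hca$. We claim that
\begin{equation}\label{frame}
W^+,\;W^-,\;[W^+,W^-]\quad\mbox{form a frame of }\hca.
\end{equation}
Let $\vartheta$ be the $1$-form on $Y$ with $\vartheta(X_0)=1$ and $\vartheta(H^\pm)=0$, and consider
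$\lambda=\vartheta+\rho\,\omega$ on $M$. Then $\lambda(V_0)=1$ and $\lambda(W^\pm)=0$. On $\hca$ we
have $\dif\rho=(X\rho)\,\omega$, so $\dif\lambda=\dif\vartheta$ there. As
$\dif\vartheta(X_0,\cdot)=0$, we get
$$
\lambda([W^+,W^-])=-\dif\lambda(W^+,W^-)=-\dif\vartheta(H^+,H^-)=2,
$$
which proves (\ref{frame}).

For the rest of the proof we fix a finite lift $\hat\alpha$, on a connected cover $\hat M$, and
denote by $\mu$ the lifted volume, normalized to have mass one. Functions and vector fields
on $M$, the action (\ref{flat}) of the simply connected group $G$, and the homotopies $U^\pm_\eta$
all lift to $\hat M$, and we keep the same notation for the lifts. Then (\ref{frame}) holds on
$\hat M$. So does (\ref{commute}), because its two sides are lifts of the same path in $\eta$ and
agree at $\eta=0$.

\medskip\noindent
{\it Step 4: excursions along the geodesic flow.} Let $a=(r,m)\in\RR\times\ZZ^\ell$ be nonzero.
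We claim that for every measurable $E\subset\hat M$ with $\mu(E)>0$, every $L>0$ and each of the
two signs,
\begin{equation}\label{excursion}
\limsup_{|n|\to\infty}\;\mu\{x\in E:\pm s(na,x)>L\}\geq\tfrac12\mu(E).
\end{equation}
By (\ref{times}), it suffices to prove this with $nr-\Theta(nm,z)$ in place of $s(na,x)$. If $m=0$
this is clear, so assume $m\neq 0$.

Write $z_i=[w^i,\tau]$ with $0\leq\tau<1$, and let $v_i(w)=\int_0^1\rho_i[w,\tau']\,\dif\tau'$.
Then $v_i$ has zero mean and a nonzero sum over some periodic orbit of $A_i$, and
$$
\Big|\Theta(nm,z)-\sum_{i=1}^\ell S_{nm_i}v_i(w^i)\Big|\leq 2\sum_{i=1}^\ell\|\rho_i\|_\infty.
$$
With respect to Lebesgue measure on $\prod\TT^{d_i}$, the terms $S_{nm_i}v_i(w^i)$ are independent.
By (E), their sum divided by $\sqrt n$ converges in distribution, as $n\to+\infty$, to a centered
normal law of positive variance. This sum is the $n$-th Birkhoff sum of $\sum_iS_{m_i}v_i$ under
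the ergodic automorphism $\prod_{m_i\neq 0}A_i^{m_i}$ of $\prod_{m_i\neq 0}\TT^{d_i}$. The map
$x\mapsto(w^1,\dots,w^\ell)$ is a finite covering on each fiber of $\hat M\to Y$, so by Fubini's
theorem it sends $\mu|_E$ to an absolutely continuous measure. Hence (F) shows that
$\Theta(nm,z)/\sqrt n$ has the same normal limit with respect to $\mu|_E/\mu(E)$. All this applies
to $-m$ as well.

If $r=0$, it follows that for each sign the set where $\pm(nr-\Theta(nm,z))>L$ has relative
measure in $E$ tending to $1/2$. If $r\neq 0$, this relative measure tends to $1$ as
$\pm nr\to+\infty$. This proves (\ref{excursion}).

\medskip\noindent
{\it Step 5: proof of} (b). Let $a\neq 0$ belong to the group acting on $\hat M$, and let $\psi$ be
a bounded measurable function invariant under $\hat\alpha(a)$. Fix $\eta$ so small that
$U=U^+_\eta$ is a diffeomorphism, and choose $C_1$ such that $\mu(U^{-1}B)\leq C_1\mu(B)$ for all
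measurable sets $B$. We show that $\psi\circ U=\psi$ almost everywhere.

If not, then $E=\{|\psi\circ U-\psi|>\delta\}$ has positive measure for some $\delta>0$. By Lusin's
theorem there is a compact set $K$ on which $\psi$ is continuous, with
$(1+C_1)\mu(\hat M\setminus K)<\mu(E)/4$. By uniform continuity there is $L>0$ such that
$$
|\psi(U^+_{\eta'}x')-\psi(x')|<\delta\qquad\mbox{whenever }
x',\,U^+_{\eta'}x'\in K\mbox{ and }|\eta'|\leq e^{-L}|\eta|.
$$
By (\ref{excursion}) there is $n$ for which $\{x\in E:s(na,x)>L\}$ has measure greater than
$\mu(E)/4$. Since $\hat\alpha(na)$ preserves $\mu$, on a positive measure subset of this set both
$x'=\hat\alpha(na)x$ and $\hat\alpha(na)Ux$ lie in $K$. By (\ref{commute}), the second point equals
$U^+_{\eta'}x'$ with $|\eta'|\leq e^{-L}|\eta|$. For almost every such $x$ the invariance of $\psi$
then gives $|\psi(Ux)-\psi(x)|<\delta$, contradicting $x\in E$.

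The other sign in (\ref{excursion}) gives the same conclusion for $U^-_\eta$. So
$\psi\circ U_\eta^\pm=\psi$ as distributions for all small $\eta$. Differentiating at $\eta=0$, we
obtain $W^+\psi=W^-\psi=0$, and therefore $[W^+,W^-]\psi=0$, in the sense of distributions. By
(\ref{frame}), $\bar\xi\psi=0$ for all $\xi\in\mathfrak{sl}(2,\RR)$. Thus $\psi$ is invariant under
the action of $G$.

This action covers the transitive action of $G$ on $Y$. Take $y_0$ with $f(y_0)=0$ and let $\Phi$
be the fiber of $\hat M$ over $y_0$; it is a finite cover, possibly disconnected, of
$\prod\TT^{d_i}$. Invariant measurable functions on $\hat M$ correspond to measurable functions on
$\Phi$ invariant under the stabilizer $G_{y_0}\cong\pi_1(Y)$. By the choice of $f$, some
$\gamma\in G_{y_0}$ has $\Delta(y_0,\gamma)=1$, and it acts on $\prod\TT^{d_i}$ as
$A_1\times\dots\times A_\ell$. A power of $\gamma$ preserves every component of $\Phi$ and acts on
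it as a hyperbolic affine map of a torus, which is ergodic. Moreover, $G_{y_0}$ permutes the
components of $\Phi$ transitively, because $\hat M$ is connected. Hence $\psi$ is constant almost
everywhere, and every nonzero element of $\hat\alpha$ is ergodic.

Finally, let $\psi$ be an eigenfunction of $\hat\alpha(a)$. Its eigenvalue is simple by ergodicity,
so there is $c\in\RR$ with $\psi\circ\hat\alpha(r,0)=e^{\mathrm{i}cr}\psi$ for all $r$. Then $\psi$ is
invariant under $\hat\alpha(r,0)$ for some $r\neq 0$, and so it is constant. This proves weak
mixing.

\medskip\noindent
{\it Step 6: proof of} (c). Let $O_i\subset Z_i$ be closed orbits, of periods $N_i$, and let $c_i$ be
the average of $\rho_i$ over $O_i$. If $m\in\ZZ^\ell$ is nonzero and $N_i$ divides $m_i$ for all $i$,
then for $x\in Y\times O_1\times\dots\times O_\ell$ we have $\Pi(0,m)x=x$ and
\begin{equation}\label{fixed}
\beta((0,m),x)=b:=\Big(\sum_{i=1}^\ell c_im_i,\;m\Big).
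\end{equation}
So $\alpha(b)$ fixes every point of $M\cap(Y\times O_1\times\dots\times O_\ell)$. This set is a finite
cover of $Y$, and in particular a $3$-manifold. Some positive multiple of $b$ belongs to the group
acting on $\hat M$ and fixes the preimage of this $3$-manifold pointwise. By (C), that multiple
cannot be an Anosov element of any action topologically conjugate to $\hat\alpha$.

Keep $O_2,\dots,O_\ell$ fixed and let $O_1$ vary. By (G) and the choice of $\rho_1$, the resulting
numbers $c_1$ are dense in an interval of positive length. For each $O_1$, the directions of the
admissible $m$ are dense among all directions in $\RR^\ell$. Since the map
$(c_1,m)\mapsto(\sum c_im_i,m)$ is a local diffeomorphism where $m_1\neq 0$, the directions of the
elements (\ref{fixed}) are dense in a nonempty open set of directions in $\RR^{1+\ell}$. By (B),
no action topologically conjugate to $\hat\alpha$ is totally Anosov.
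\end{proof}

\begin{remark}\label{family}
The manifold $M$ does not depend on the functions $\rho_i$, and Steps 1 and 2 use no property of
these functions other than smoothness and (\ref{small}). Replacing each $\rho_i$ by $\ve\rho_i$, we
obtain a smooth family $\alpha_\ve$, $0\leq\ve\leq 1$, of volume preserving Anosov actions on $M$.
For $\ve>0$ they satisfy all the conclusions of Theorem \ref{main}.
\end{remark}

We now return to the questions of $\S$\ref{intro}.

\medskip\noindent
{\bf Question (ii)}. A finite index subgroup of $\RR\times\ZZ^\ell$ is again isomorphic to
$\RR\times\ZZ^\ell$. As $\ell\geq 1$, any continuous homomorphism from this group to $\RR$ or $\ZZ$
has a nonzero element $a$ in its kernel. A map which intertwines a finite lift $\hat\alpha$ with a
flow or with a single transformation through this homomorphism is invariant under
$\hat\alpha(a)$. By (b), it is constant almost everywhere if it is measurable, and constant if it is
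continuous. Thus $\alpha$ has no nontrivial rank one factor in the smooth, the continuous or the
measurable category. On the other hand, an algebraic action smoothly conjugate to $\hat\alpha$ would
be Anosov, hence totally Anosov by (D), and this contradicts (c).

\medskip\noindent
{\bf Question (i)}. Take all $d_i=2$, so that $\alpha$ is Cartan and preserves a volume. An Anosov
element $a$ is ergodic, so it has a dense forward orbit. Applying (B) to a narrow cone around
$a$, we see that $\alpha$ is cone transitive. We have just shown that $\alpha$ has no rank one factors
and that no finite lift of it is smoothly conjugate to an algebraic action. Hence the Katok--Spatzier
conjecture fails for $\RR\times\ZZ^\ell$ for every $\ell\geq 1$. Other values of the $d_i$ give
counterexamples in all dimensions $n\geq 2\ell+3$.

\medskip\noindent
{\bf Question (iii)}. The negative answer is part (c) of the theorem.

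\medskip\noindent
{\bf Question (iv)}. For the action $\alpha_0$ of Remark \ref{family} we have $s((r,m),x)=r$. The
projection $M\to Y$ therefore exhibits the geodesic flow as a rank one factor of $\alpha_0$. The
actions $\alpha_\ve$, $\ve>0$, have no rank one factors and converge to $\alpha_0$ in the $C^\infty$
topology as $\ve\to 0$.

\medskip\noindent
{\bf Question (v)}. Let $F_\ve$ be the set of elements $b$ for which $\alpha_\ve(b)$ has a fixed point.
Such an element has the form $\beta(c,x)$ with $\Pi(c)x=x$. Each of the flows $X_0,\dots,X_\ell$ has
countably many closed orbits, so $F_\ve$ is countable, and so is
$$
R_\ve=\{\theta\in\RR: b_1-b_2=\theta b_3\mbox{ for some }b_1,b_2,b_3\in F_\ve,\;b_3\neq 0\}.
$$
The set $R_\ve$ is unchanged by topological conjugacies and by continuous automorphisms of
$\RR\times\ZZ^\ell$, since the latter are restrictions of linear maps. Take two closed orbits in $Z_1$
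with different $\rho_1$-averages $c_1,c_1'$, a common multiple $N$ of their periods, and a closed orbit
of the geodesic flow, of period $T$, on which $\omega$ has zero integral (any null-homologous closed
geodesic gives one). With $m=(N,0,\dots,0)$, the elements $(\ve Nc_1,m)$, $(\ve Nc_1',m)$ and $(T,0)$
belong to $F_\ve$. Hence $\ve N(c_1-c_1')/T\in R_\ve$. It follows that each $\alpha_\ve$ is conjugate,
up to an automorphism, to only countably many members of the family. In particular none of
them is locally rigid.

\medskip

The smallest case can be written down in a few lines.

\begin{example}
Let $\ell=1$, let $Y$ be the unit tangent bundle of a hyperbolic surface of genus two, and let
$Z_1$ be the mapping torus of
$$
A_1=\left[\begin{array}{cc}2&1\\1&1\end{array}\right].
$$
Take $\rho[w,\tau]=\ve\chi(\tau)\cos(2\pi w_1)$ as above. By (\ref{fields}), the generators of the
action on $Y\times Z_1$ are the commuting vector fields
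$$
V_0=\frac{X_0+\vp X_1}{1+\vp\rho},\qquad V_1=\frac{X_1-\rho X_0}{1+\vp\rho}.
$$
The flow of $V_0$ and the time one map of $V_1$ preserve the $5$-manifold
$M=\{(y,z):p_1(z)=f(y)\}$. They generate a volume preserving Cartan action of $\RR\times\ZZ$ which
has no rank one factors and is not algebraic.
\end{example}

\begin{remark}
All the actions $\alpha_\ve$ have the same orbits, namely the intersections of $M$ with the orbits of
$\Pi$. Our examples are therefore consistent with the versions of the conjecture which assume that
the action is totally Anosov, or that no time change of it has a rank one factor. They also say
nothing about the case $k=0$. To make the first coordinate discrete in the same way, one would
need $\rho_i=\omega_i(X_i)$ for a closed $1$-form $\omega_i$ on $Z_i$. But $H^1(Z_i;\RR)$ is spanned by
$\dif p_i$, so such a function has the same average over all closed orbits.
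\end{remark}

\end{document}
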